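# Surgery in codimension p+2 and the classification of 2-connected manifolds of positive 2-curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p\ge2$ and $n\ge p+5$, we show that positive $p$-curvature on $n$-manifolds is preserved by surgeries of codimension $p+2$, one less than was known. We deduce that a closed 2-connected manifold of dimension at least 5 has a metric of positive 2-curvature if and only if its $\alpha$-invariant vanishes. This completes and extends the classification begun by Botvinnik and Labbi. It proves one direction of their conjecture on string manifolds and disproves the other, even rationally. We also prove a stable classification for every $p$.

## 1. Introduction

Manifolds are smooth, and those in the theorems are closed. For a subspace $W$ of a tangent space of $(M^n,g)$, with orthonormal basis $(e_i)$, put $\sigma(W)=\sum_{i\ne j}K(e_i,e_j)$. The *$p$-curvature* of a tangent $p$-plane $V$ is
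$$s_p(V)=\sigma(V^\perp),\qquad 0\le p\le n-2 .$$
Positivity of $s_p$ implies positivity of $s_{p-1}$, and $s_0$ is the scalar curvature. So a spin manifold with $s_p>0$ has $\alpha(M)=0$ in $KO_n$ [Hi].

### Previous results

Labbi [La] proved that $s_p>0$ is preserved by surgeries of codimension at least $p+3$. Using Stolz's theorem [St], he showed that a 2-connected manifold of dimension at least 7 admits $s_1>0$ if and only if $\alpha=0$. Hoelzel's general surgery criterion [Ho] and the later work [BSW, FK] require the same codimension $p+3$. The reason is that the model $S^{p+1}\times\mathbb R^{n-p-1}$ for the next codimension has only $s_p\ge0$.

Botvinnik and Labbi [BL] studied 3-connected manifolds $M$ of dimension at least 9.

* Their Theorem A states that a *non-string* $M$ admits $s_2>0$ if and only if $\alpha(M)=0$.
* If $M$ is string and its Witten genus $\phi_W(M)$ vanishes, then some connected sum $M\#\cdots\#M$ admits $s_2>0$. The same holds for $s_p$, $p\le5$, if $M$ is $(p+1)$-connected and $n\geq 2p+5$.
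* Their Conjecture C says that a string $M$ admits $s_2>0$ if and only if its class in $\mathrm{tmf}_n$ vanishes.

By a theorem of McTague [Mc], the number of summands in the second statement can be taken to be a power of 6. Li [Li] recently represented the rational kernel of $\hat A$ in string bordism by Cayley plane bundles with fibrewise positive *scalar* curvature. To my knowledge, the string case of the classification for $s_2$ has remained open.

### New results

**Theorem 1.** *A 2-connected manifold $M$ of dimension $n\ge5$ admits a metric with $s_2>0$ if and only if $\alpha(M)=0$.*

Compared with [BL, Theorem A], the non-string hypothesis is removed, the connectivity drops from 3 to 2, and the dimension bound drops from 9 to 5.

**Corollary 2.** *The "if" part of Conjecture C is true. The "only if" part is false: for $k=6$ and for every $k\ge8$ there is a 7-connected $4k$-manifold with $s_2>0$ and nonzero Witten genus.*

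This also gives a negative answer to the question in [BL, §5.3] of whether $s_2>0$ forces $\phi_W=0$. Some compact Lie groups were known to represent nonzero *torsion* classes of $\mathrm{tmf}_*$ (see [Re]). The classes here have infinite order.

The main tool is a stronger surgery theorem.

**Theorem 3.** *Let $p\ge2$ and $n\ge p+5$. If $M^n$ admits a metric with $s_p>0$, so does every manifold obtained from $M$ by a surgery of codimension at least $p+2$.*

The analogue for $p=0$ is false, since tori arise from spheres by surgeries of codimension at least 2.

Let $BO\langle\ell\rangle$ be the $(\ell-1)$-connected cover of $BO$. A map is $k$-connected if it is bijective on $\pi_i$ for $i<k$ and onto on $\pi_k$.

**Theorem 4.** *Let $p\ge2$, $\ell\ge4$ and $n\ge\max(2p+2,p+5)$. Let $M^n$ have a $BO\langle\ell\rangle$-structure whose structure map is $(p+1)$-connected. This holds, for example, if $M$ is $p$-connected and $\ell\ge p+2$. If $M$ is $BO\langle\ell\rangle$-bordant to a manifold with $s_p>0$, then $M$ admits $s_p>0$.*

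*In particular, if $M^n$ is 3-connected, $n\ge8$, and $\frac12p_1:\pi_4(M)\to\mathbb Z$ is onto, then $M$ admits $s_3>0$ if and only if $\alpha(M)=0$.*

The bordism theorem of [BL] requires $M$ to be $(p+1)$-connected, $\ell\ge p+3$ and $n\ge2p+5$.

For arbitrary $p$, the $\alpha$-invariant is the only stable obstruction.

**Theorem 5.**

*(a) Let $M$ be $S^3$, or a 2-connected manifold of dimension at least 7 with $\alpha(M)=0$. For every $p$ and every manifold $Y$ of positive dimension there is $k_0$ such that $M\times Y^k\times Z$ admits $s_p>0$ for all $k\ge k_0$ and all $Z$.*

*(b) There is $n_0$ with the following property. If $3\le p\le6$ and $M$ is a $p$-connected string manifold of dimension at least $n_0$, then $\hat A(M)=0$ if and only if the connected sum of $6^j$ copies of $M$ admits $s_p>0$ for some $j$.*

The integral classification of string manifolds for $p\ge3$ is not settled here.

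### Method

We deform $S^{p+1}\times\mathbb R^m$ by letting the flat metric on $\mathbb R^m$ vary over the sphere, with constant volume. As in Sol geometry, this creates positive curvature along $\mathbb R^m$ and negative mixed curvature. On the critical planes, every direction of the sphere contributes to the gain. Only one direction contributes to the loss, with weight two. So there is a net gain once the sphere has dimension at least 3.

The neck and the bordism argument follow the scheme of Gromov and Lawson [GL]. Chen and Zhang [CZ] also use a second-order gain to perform a borderline surgery. They treat biorthogonal curvature on 4-manifolds and use a different deformation.

## 2. Curvature preliminaries

Our convention is $R(e,f,e,f)=K(e,f)$ for orthonormal $e,f$. In coordinates,
$$
\begin{aligned}
R_{ijkl}={}&\tfrac12(\partial_j\partial_kg_{il}+\partial_i\partial_lg_{jk}-\partial_i\partial_kg_{jl}-\partial_j\partial_lg_{ik})\\
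&+\langle\nabla_j\partial_k,\nabla_i\partial_l\rangle-\langle\nabla_i\partial_k,\nabla_j\partial_l\rangle .
\end{aligned}\tag{1}
$$
Let $R$ be an algebraic curvature tensor on a Euclidean space $E$. For a symmetric endomorphism $\Pi$ with eigenvalues $\lambda_i$ and orthonormal eigenvectors $e_i$, put
$$R[\Pi]=\sum R_{ijkl}\Pi_{ik}\Pi_{jl}=\sum_{i\ne j}\lambda_i\lambda_jK(e_i,e_j).$$
Then $\sigma(W)=R[\Pi_W]$, where $\Pi_W$ is the orthogonal projection onto $W$.

We say that $R$ is *supported on* a subspace $E_1$ if it is pulled back from $E_1$ by orthogonal projection. In that case $R[\Pi]$ depends only on the compression $\Pi_{E_1}\Pi|_{E_1}$.

**Lemma 2.1.** *Let $R$ be supported on $E_1$, with sectional curvatures at least $\kappa\ge0$ on $E_1$. Let $V\subset E$ be a $p$-plane.*

*(a) If $\dim E_1\ge p+2$, then $s_p(V)\ge2\kappa$.*

*(b) If $\dim E_1=p+1$, then $s_p(V)\ge2\kappa\theta^2$, where $\theta^2=\operatorname{tr}(\Pi_V\Pi_{E_1^\perp})$.*

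*Proof.* The compression of $\Pi_{V^\perp}$ has eigenvalues in $[0,1]$, and at least $\dim E_1-p$ of them equal 1. This gives (a). In (b), one eigenvalue is 1 and the trace is $(p+1)-(p-\theta^2)$. So the other eigenvalues sum to $\theta^2$. ∎

We use a standard consequence of O'Neill's formulas [Be, Ch. 9].

**Shrinking fibres.** Consider a bundle over a closed manifold with compact fibre $F$, whose structure group acts by isometries. Its total space has metrics whose curvature tensors are uniformly as close as we like to those of $F\times\mathbb R^j$. By Lemma 2.1(a), such $\mathbb HP^2$-bundles admit $s_6>0$, and such $\mathbb OP^2$-bundles admit $s_{14}>0$.

### Volume-preserving warping

Let $(B,g_B)$ be a Riemannian manifold. Let $h$ be a smooth map from $B$ to the positive definite symmetric $m\times m$ matrices of determinant 1. Give $B\times\mathbb R^m$ the metric $g_B+h$. For $X,X'\in TB$ set
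$$P_X=\tfrac12h^{-1}\partial_Xh,\qquad S(X,X')=\operatorname{tr}(P_XP_{X'}).$$
The operator $P_X$ is traceless and $h$-self-adjoint.

Let $(X_\mu)$ be an orthonormal basis of $T_bB$, and write $P_\mu=P_{X_\mu}$. For constant vector fields $\xi,\zeta$ on $\mathbb R^m$ we have
$$\nabla_X\xi=P_X\xi,\qquad \nabla_\xi\zeta=-\sum_\mu\langle P_\mu\xi,\zeta\rangle X_\mu .$$
By (1), $R$ restricts to $R^B$ on $TB$, and components with an odd number of entries in $\mathbb R^m$ vanish. The remaining components are
$$
\begin{aligned}
R(X,\xi,X',\zeta)&=-\tfrac12(\nabla^2_{X,X'}h)(\xi,\zeta)+\langle P_{X'}\xi,P_X\zeta\rangle,\\
R(X,X',\xi,\zeta)&=\langle P_{X'}\xi,P_X\zeta\rangle-\langle P_X\xi,P_{X'}\zeta\rangle,\\
R(\xi,\zeta,\xi',\zeta')&=\sum_\mu\big(\langle P_\mu\xi,\zeta'\rangle\langle P_\mu\zeta,\xi'\rangle-\langle P_\mu\xi,\xi'\rangle\langle P_\mu\zeta,\zeta'\rangle\big).
\end{aligned}\tag{2}
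$$
Differentiating $\operatorname{tr}(h^{-1}dh)=0$ gives $\operatorname{tr}(h^{-1}\nabla^2h)=4S$. Hence, for an $h$-orthonormal basis $(\xi_i)$,
$$\sum_iR(X,\xi_i,X',\xi_i)=-S(X,X'),\qquad \sum_iR(\xi,\xi_i,\zeta,\xi_i)=\sum_\mu\langle P_\mu\xi,P_\mu\zeta\rangle.\tag{3}$$
It follows that for every subspace $U\subset T_bB$,
$$\sigma(U\oplus\mathbb R^m)=\sigma_B(U)+\operatorname{tr}S-2\operatorname{tr}(S|_U).\tag{4}$$

The next lemma lets us replace $\mathbb R^m$ by a large compact manifold.

**Lemma 2.2 (freezing).** *Let $(Y,g_Y)$ be compact, possibly with boundary. Let $H(b,y)$ be a smooth family of positive symmetric endomorphisms of $T_yY$. Let $g_\varepsilon\to g_B$ in $C^2$ on compact subsets of $B$ as $\varepsilon\to0$. Then, in suitable orthonormal frames, the curvature tensor of*
$$g_\varepsilon+\varepsilon^{-2}g_Y(H\cdot,\cdot)$$
*at $(b,y)$ converges to that of the frozen metric $g_B+g_Y(H(\cdot,y)\cdot,\cdot)$ on $B\times T_yY$. The convergence is uniform on compact subsets of $B\times Y$.*

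*Proof.* Use finitely many charts of $Y$, and near $y$ substitute $y+\varepsilon z$ for the coordinates. Each $z$-derivative of a metric coefficient then carries a factor $\varepsilon$. So the 2-jets at $z=0$ converge uniformly to those of the frozen metric. ∎

## 3. A warped cone with positive p-curvature

Fix $p\ge2$ and put $q=p+1\ge3$. Let $\gamma$ be the metric of the unit sphere $S^q\subset\mathbb R^{q+1}$.

A *quadruple* on a Euclidean space consists of traceless symmetric endomorphisms $A_1,\dots,A_4$ with $\operatorname{tr}(A_iA_j)=\delta_{ij}$. Quadruples exist in every dimension $m\ge3$ and form a compact set. For $x\in\mathbb R^{q+1}$ write $A(x)=x_1A_1+\dots+x_4A_4$.

**Proposition 3.1.** *Given $m\ge3$ and $c_0\in[0,1)$, there is $a_0>0$ with the following property. For all $0<a\le a_0$, all $c\in[0,c_0]$ and all quadruples on $\mathbb R^m$, the metric*
$$e^{-2ct}(dt^2+\gamma)+\exp(2aA(x))$$
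*on $\mathbb R\times S^q\times\mathbb R^m$ has $s_p>0$.*

*Proof.* A translation in $t$, combined with a dilation of $\mathbb R^m$, is a homothety. So we may work at $t=0$. Using $\exp(-aA(x))$ on the last factor, identify the tangent space with the fixed Euclidean space
$$E=\mathbb R\partial_t\oplus E_1\oplus\mathbb R^m,\qquad E_1=T_xS^q .$$
Below, $C$ denotes constants independent of $a\in[0,1]$, $c$, $x$, the quadruple and the plane. Taylor expansion of the curvature tensor gives
$$R_a=R_0+aD_1+a^2D_2(a),\qquad |D_1|,\,|D_2(a)|\le C .$$
Let $V$ be a $p$-plane. Put $\Pi=\Pi_{V^\perp}$ and $\theta^2=\operatorname{tr}(\Pi_V\Pi_{E_1^\perp})$, with $\theta\ge0$.

*Order zero.* The tensor $R_0$ is supported on $E_1$, where it has constant curvature $1-c^2\ge\kappa:=1-c_0^2$. By Lemma 2.1(b),
$$R_0[\Pi]\ge2\kappa\theta^2.$$

*Order one.* Use Greek indices for $\mathbb R\partial_t\oplus E_1$ and Latin indices for $\mathbb R^m$. By (2), the only components of $D_1$, up to symmetries, are $(D_1)_{\mu i\nu j}=-(\nabla^2_{\mu\nu}A)_{ij}$. Thus
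$$D_1[\Pi]=-2\sum(\nabla^2_{\mu\nu}A)_{ij}\,(\Pi_{\mu\nu}\Pi_{ij}-\Pi_{\mu j}\Pi_{i\nu}).$$
Every unit vector $\xi\in\mathbb R^m$ has $|\Pi_V\xi|\le\theta$. Hence $|\Pi_{ij}-\delta_{ij}|\le\theta^2$ and $|\Pi_{\mu j}|\le\theta$. The contribution of $\delta_{ij}$ vanishes because $A$ is traceless. Therefore
$$|D_1[\Pi]|\le C\theta^2.$$

*Order two.* There is a $p$-plane $V_0\subset E_1$ with $|\Pi_V-\Pi_{V_0}|\le C\theta$. Indeed, take the projection of $V$ to $E_1$ if $\theta\le\frac12$, and any $V_0$ otherwise. Then
$$V_0^\perp=\operatorname{span}(\partial_t,v)\oplus\mathbb R^m$$
for a unit vector $v\in E_1$. Put $\Pi_0=\Pi_{V_0^\perp}$.

We have $R_0[\Pi_0]=D_1[\Pi_0]=0$. Also $K(\partial_t,v)=0$ and $P_{\partial_t}=0$. So (4) gives
$$a^2D_2(a)[\Pi_0]=\operatorname{tr}S-2S(v,v).$$
For a unit vector $X\in E_1$ we have $P_X=aA(X)+O(a^2)$, so
$$S(X,X)=a^2(X_1^2+\dots+X_4^2)+O(a^3),$$
where $X_1,\dots,X_4$ are the first four coordinates of $X$ in $\mathbb R^{q+1}$. Consequently
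$$\operatorname{tr}S=a^2(4-x_1^2-\dots-x_4^2)+O(a^3)\ge3a^2-Ca^3,\qquad S(v,v)\le a^2+Ca^3 .$$
Hence $D_2(a)[\Pi_0]\ge1-Ca$, and so $D_2(a)[\Pi]\ge1-Ca-C\theta$.

Adding the three estimates gives, for small $a$,
$$s_p(V)\ge(2\kappa-Ca)\theta^2+a^2(1-Ca-C\theta)\ge\kappa\theta^2-Ca^2\theta+\tfrac12a^2 .$$
The right side is positive for all $\theta$ once $0<C^2a^2<2\kappa$. ∎

A *quadruple field* on a Riemannian manifold $Y$ is a smooth choice of a quadruple on each $T_yY$. We write $A(x,y)$ for the resulting endomorphisms.

**Corollary 3.2.** *Let $Y^m$ be compact, possibly with boundary, and carry a quadruple field. For $0<a\le a_0$ and all sufficiently small $\varepsilon>0$, the metric*
$$\varepsilon^2\gamma+g_Y(e^{2aA(x,y)}\cdot,\cdot)$$
*on $S^{p+1}\times Y$ has $s_p>0$.*

*Proof.* The product of the frozen metric with a line is the metric of Proposition 3.1 with $c=0$. Taking $p$-planes orthogonal to that line shows that the frozen metric has $s_p>0$. Now apply Lemma 2.2. ∎

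For example, $S^3\times T^3$ admits $s_2>0$.

**Lemma 3.3.** *For $m\ge3$, every Riemannian $m$-sphere $(N,g_N)$ has a quadruple field. Give $D^{m+1}$ a metric equal to $d\tau^2+g_N$ on a collar. Then the field extends to $D^{m+1}$ so that, near the boundary, it is independent of $\tau$ and annihilates $\partial_\tau$.*

*Proof.* On a $d$-manifold, a quadruple field is a section of a bundle with fibre the Stiefel manifold $V_4(\mathbb R^r)$, where $r=d(d+1)/2-1$. This fibre is $(r-5)$-connected, and $r-5\ge d-1$ for $d\ge4$. So for $d\ge4$ sections exist, and sections given on a collar extend. The remaining case $N=S^3$ is parallelizable. ∎

## 4. Proof of Theorem 3

By [La] it suffices to treat codimension exactly $p+2=q+1$. Let $g$ be a metric on $M$ with $s_p>0$. Let $N\cong S^m$ be the surgery sphere, so $m=n-p-2\ge3$.

Orthonormalize the normal framing, and use the normal exponential map to identify a neighbourhood of $N$ with $N\times\{z\in\mathbb R^{q+1}:|z|<r_0\}$. This does not change the diffeomorphism type of the result of the surgery. Put $r=|z|$. Then
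$$g=g_0+\phi,\qquad g_0=g_N+dz^2,$$
where $g_N$ is the induced metric and $\phi$ is a smooth tensor vanishing along $N$.

Fix a metric on $D^{m+1}$ and quadruple fields as in Lemma 3.3. Fix a smooth function $\beta:\mathbb R\to[0,1]$ with $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$. Put $\chi(s)=1-\beta(s-1)$, so that $\chi=1$ for $s\le1$ and $\chi=0$ for $s\ge2$.

### Step 1. Making the metric a product near N

On $M\setminus N$ consider
$$g'=g+\big(e^{-2\eta\chi(r/r_1)\sqrt r}-1\big)dz^2,\qquad g''=g'-\chi(r/r_2)\,\phi .$$
We choose $r_1$, then $\eta\in(0,1]$, then $r_2$, so that $g''$ has $s_p>0$.

Work in finitely many product charts. On $r\le r_1$, with $r_1$ small, we have
$$g'-g=-2\eta\sqrt r\,dz^2+\psi,\qquad |\partial^j\psi|\le C\eta r^{1-j}\quad(j=0,1,2).$$
The constants are independent of $\eta$ and $r_1$. In particular $|\partial(g'-g)|\le C\eta r^{-1/2}$. By (1),
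$$R(g')=R(g)+\eta L+O(\eta/r),$$
where $L$ is the first line of (1) applied to $-2\sqrt r\,dz^2$.

With respect to $g_0$, the tensor $L$ is supported on $\mathbb R^{q+1}$, and $|L|\le Cr^{-3/2}$. Its sectional curvature on a plane in $\mathbb R^{q+1}$ is the trace of $\operatorname{Hess}\sqrt r$ on that plane. This Hessian has the eigenvalue $-\frac14r^{-3/2}$ once and the eigenvalue $\frac12r^{-3/2}$ with multiplicity $q$. So these sectional curvatures are at least $\frac14r^{-3/2}$.

Let $W$ be any tangent subspace of codimension $p$. The number $\sigma(W)$ is obtained by contracting the curvature tensor twice with the inverse of the metric restricted to $W$. We have $g'-g=O(\eta\sqrt r)$ and $g'-g_0=O(\sqrt r)$. Lemma 2.1(a), applied to $L$, therefore gives
$$\sigma_{g'}(W)\ge\sigma_g(W)+\eta\big(\tfrac12r^{-3/2}-Cr^{-1}\big).$$
Choose $r_1<r_0/2$ so that $\sigma_{g'}(W)\ge\frac14\eta r^{-3/2}$ for all $r\le r_1$ and all $\eta\in(0,1]$. Then choose $\eta$ so small that $s_p>0$ persists on the compact set $r_1\le r\le2r_1$.

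The tensor $\chi(r/r_2)\phi$ is supported in $r\le2r_2$. For $j\le2$, its $j$-th derivatives are $O(r^{1-j})$, uniformly in $r_2$. By (1), subtracting it changes $\sigma(W)$ by $O(1/r)$. For small $r_2<r_1/2$, this change is smaller than $\frac14\eta r^{-3/2}$ on the support. So $g''$ has $s_p>0$.

On $r\le r_2$ we now have $g''=g_N+e^{-2\eta\sqrt r}dz^2$.

### Step 2. Creating a cone angle

Put $r=e^{-t}$. We consider metrics of the form
$$g_N+\rho(t)^2(dt^2+\gamma),\qquad\text{and write } c=-\rho'/\rho.\tag{5}$$
The curvature operator of the second factor has eigenvalue $c'/\rho^2$ on $\partial_t\wedge TS^q$ and eigenvalue $(1-c^2)/\rho^2$ on $\Lambda^2TS^q$. When both are nonnegative, Lemma 2.1(a) gives
$$s_p\ge2\rho^{-2}\min(c',1-c^2)-C_N,$$
where $C_N$ depends only on $g_N$.

Put $b(t)=\frac\eta2e^{-t/2}$. The metric $g''$ has the form (5) with $\rho\le e^{-t}$ and $c=1-b$. Choose $t_0>0$ with $e^{-t_0}<r_2$, $b(t_0)\le\frac14$ and $\frac\eta2e^{t_0/2}>C_N$. Then a metric (5) has $s_p>0$ at every $t\ge t_0$ where
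$$\rho\le e^{-t/2},\qquad c'\ge b/2,\qquad \tfrac12\le c\le1-b.\tag{6}$$
Indeed, at such points $s_p\ge e^tb-C_N>0$.

From now on we modify $c$ for $t\ge t_0$ and define $\rho$ by $\rho'=-c\rho$, keeping $\rho(t_0)$ fixed. The first inequality in (6) holds as long as $c$ has stayed at least $\frac12$.

Take $c=1-b-\delta\beta(t-t_0)$. For small $\delta\in(0,\frac14]$, positivity persists on $[t_0,t_0+1]$ by compactness. It holds for $t\ge t_0+1$ by (6). Fix such a $\delta$.

### Step 3. A model neck from the cone to a cylinder

Put $c_0=1-\delta/2$. Let $a_0$ be as in Proposition 3.1, valid for both fibre dimensions $m$ and $m+1$. We choose a number $a>0$ and a function $c_*$ so that the metric
$$G_*=\rho_*(s)^2(ds^2+\gamma)+\exp\big(2a\beta(s-2)A(x)\big),\qquad \rho_*(s)=\exp\Big(-\int_0^sc_*\Big),$$
has $s_p>0$ on $s\ge1$, for every quadruple on $\mathbb R^m$.

On $(-\infty,3]$, let $c_*$ be smooth and nondecreasing, with
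$$c_*=1-\delta\ \text{ for } s\le0,\qquad c_*'>0\ \text{ on }[1,3],\qquad c_*(3)<c_0 .$$
On $[1,3]$ the $(p+2)$-dimensional base has positive sectional curvature. So $G_*$ has $s_p>0$ there when $a=0$, by Lemma 2.1(a). By compactness the same holds for small $a>0$. Fix such an $a\le a_0$.

For $s\ge3$ the warping does not depend on $s$. By (2), second derivatives of the base metric enter the curvature only through $R^B$. So after rescaling by the constant $\rho_*(s)^{-2}$, the curvature tensor of $G_*$ at $(s,x)$ is
$$R_{\rm cone}+c_*'(s)R'.$$
Here $R_{\rm cone}$ is the curvature tensor at $t=0$ of the metric of Proposition 3.1 with $c=c_*(s)$. The curvature operator of $R'$ is the projection onto $\partial_s\wedge T_xS^q$, so $R'$ has $s_p\ge0$.

By Proposition 3.1 and compactness, $s_p(R_{\rm cone})$ has a positive lower bound for $c\in[0,c_0]$. Hence there is $\nu>0$ such that $G_*$ has $s_p>0$ at every $s\ge3$ where
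$$0\le c_*\le c_0,\qquad c_*'\ge-\nu .$$
Extend $c_*$ smoothly to $\mathbb R$, subject to these inequalities, so that $c_*=0$ on $[s_*,\infty)$ for some $s_*>3$.

### Step 4. Inserting the neck and the handle

For $T>t_0+1$ and $t\ge t_0+1$, put
$$c(t)=c_*(t-T)-\chi(t-T)\,b(t),$$
$$G_T=\rho(t)^2(dt^2+\gamma)+g_N\big(e^{2a\beta(t-T-2)A(x,y)}\cdot,\cdot\big).$$
We check positivity on three ranges.

* For $t\le T$, this is the metric of Step 2.
* For $T\le t\le T+1$, it has the form (5) and satisfies (6).
* For $T+1\le t\le T+s_*+1$, put $s=t-T$ and $\varepsilon=\rho(T)$. As $T\to\infty$, we have $\varepsilon\to0$. Also $b(T+s)\to0$ with all derivatives, so $\rho(T+s)/\varepsilon\to\rho_*(s)$ smoothly on this range. By Lemma 2.2, the curvature of $\varepsilon^{-2}G_T$ converges uniformly to that of the models $G_*$. So $s_p>0$ for large $T$.

For $t\ge T+s_*$, the function $\rho$ is a constant $\varepsilon'$, and $\varepsilon'\to0$ as $T\to\infty$. With $\tau=\varepsilon't$, the metric there is
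$$\varepsilon'^2\gamma+d\tau^2+g_N(e^{2aA(x,y)}\cdot,\cdot).$$
This is the collar form of the metric of Corollary 3.2 on $S^q\times D^{m+1}$, with parameter $\varepsilon'$. That metric has $s_p>0$ for large $T$.

Cut at $t=T+s_*+1$ and glue in $S^q\times D^{m+1}$. The result is the surgered manifold, with a smooth metric of positive $p$-curvature. ∎

## 5. Bordism and classification

The following lemma is standard.

**Lemma 5.1.** *Let $\ell\ge4$, $k\ge3$ and $n\ge\max(2k,k+4)$. Suppose that the structure map $M^n\to BO\langle\ell\rangle$ is $k$-connected and that $M$ is $BO\langle\ell\rangle$-bordant to $M_0$. Then $M$ is obtained from the disjoint union of $M_0$ and some standard spheres by surgeries of codimension at least $k+1$.*

*Proof.* Let $\mathcal W$ be a bordism, which we may take to be connected. Since $2k<n+1$, interior surgeries on spheres of dimension at most $k$ make $\pi_i\mathcal W\to\pi_iBO\langle\ell\rangle$ injective for $i\le k$. These maps are also onto, because $M\subset\mathcal W$. So the pair $(\mathcal W,M)$ is $k$-connected.

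As $k\le\dim\mathcal W-4$, handle trading [Wa] gives a handle decomposition of $\mathcal W$ on $M$ with no handles of index at most $k$. Read from $M_0$, all its handles have index at most $n-k$. The 0-handles add spheres, and the other handles are surgeries of codimension at least $k+1$. ∎

We also use the theorem of Stolz [St] (see also [KS]): *every class in the kernel of $\alpha:\Omega_n^{\rm spin}\to KO_n$ is represented by a possibly empty $\mathbb HP^2$-bundle with structure group $PSp(3)$, acting by isometries.*

**Proof of Theorem 4.** The first assertion follows from Lemma 5.1 with $k=p+1$ and Theorem 3.

For the second, $\frac12p_1$ identifies $\pi_4BSpin$ with $\mathbb Z$, so the map $M\to BSpin=BO\langle4\rangle$ is 4-connected. If $\alpha(M)=0$, then $M$ is spin bordant to an $\mathbb HP^2$-bundle, which admits $s_3>0$. Apply the first assertion with $p=3$. The converse follows from [Hi]. ∎

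**Proof of Theorem 1.** Necessity follows from [Hi].

Let $n\ge7$ and $\alpha(M)=0$. Since $BSpin$ is 3-connected, the map $M\to BSpin$ is 3-connected. By Stolz's theorem, $M$ is spin bordant to a manifold with $s_2>0$. Theorem 4 with $p=2$ and $\ell=4$ applies.

For $n=5,6$, Smale's classification [Sm] shows that $M$ is a standard sphere or a connected sum of copies of $S^3\times S^3$. Apply Lemma 2.1(b) to both factors of the round product $S^3\times S^3$. The two values of $\theta^2$ sum to 2, so $s_2\ge4$. Connected sums are surgeries of codimension 6, which are covered by [La]. ∎

*Remark.* This proof does not use [BL, Theorem A]. The argument in §3.1 of the arXiv version of [BL] shows that $H_4(\mathcal W,M)$ is finite, whereas handle cancellation requires it to vanish. It does vanish when $\frac12p_1(M)$ is primitive. Theorem 1 covers all cases.

### The Witten genus

Recall that $\phi_W$ is a ring homomorphism on $\Omega_*^{\rm string}$. It sends a $4k$-manifold to a modular form of weight $2k$ with integral $q$-expansion and constant term $\hat A$, and it is zero in other dimensions [HBJ].

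Let $Y_8$ and $Y_{12}$ be almost parallelizable manifolds of dimensions 8 and 12, with $\hat A=1$ and $\hat A=2$ respectively [MK]. They are string. The spaces of modular forms of weights 4 and 6 are one-dimensional, so $\phi_W(Y_8)=E_4$ and $\phi_W(Y_{12})=2E_6$.

By surgery, every string class of dimension at least 16 has a 7-connected representative. Let $Q^{24}$ be such a representative of $4[Y_8]^3-[Y_{12}]^2$. Then
$$\phi_W(Q)=4(E_4^3-E_6^2)=2^8\,3^3\,\Delta,\qquad\alpha(Q)=0.\tag{7}$$

**Proof of Corollary 2.** On string bordism, $\alpha$ factors through $\mathrm{tmf}_*$. Indeed, it is the constant term of the $KO_*[[q]]$-valued Witten genus (see [BL, §1.4]). So Theorem 1 gives the "if" part.

For the counterexamples, apply Theorem 1 to 7-connected representatives of $Q\times Y_8^i\times Y_{12}^j$. These have $\alpha=0$ and $\phi_W\neq0$. Their dimensions are $4(6+2i+3j)$, which gives all the stated values. ∎

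## 6. Proof of Theorem 5

Let $\mathcal C$ be the set of algebraic curvature tensors $R$ on $\mathbb R^n$ for which there is a positive definite symmetric $S$ such that
$$F_{R,S}(\Pi):=R[\Pi]+\operatorname{tr}S-2\operatorname{tr}(S\Pi)>0\quad\text{for all symmetric }\Pi\text{ with }0\le\Pi\le1.\tag{8}$$
The expression is linear in $(R,S)$, and the set of such $\Pi$ is compact. So $\mathcal C$ is an open, convex, $O(n)$-invariant cone.

**Lemma 6.1.** *Each manifold $M$ in Theorem 5(a) has a metric whose curvature lies in $\mathcal C$.*

*Proof.* We first show that $\mathcal C$ contains every $R$ that is supported on a subspace $E_1$ of dimension $d\ge3$ and has positive sectional curvature there. Scale so that $K\ge1$ on $E_1$, and take $S=\Pi_{E_1}$. If $\lambda_1,\dots,\lambda_d\in[0,1]$ are the eigenvalues of the compression of $\Pi$, then
$$F_{R,S}(\Pi)\ge\sum_{i\ne j}\lambda_i\lambda_j+d-2\sum_i\lambda_i .$$
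The right side is affine in each $\lambda_i$, so its minimum is attained at a vertex of the cube. At a vertex with $j$ ones, it equals $j^2-3j+d\ge d-2>0$. Adding a small multiple of the identity makes $S$ positive definite.

Thus $\mathcal C$ contains the curvature tensors of $S^3\times\mathbb R^{n-3}$, $S^n$ and $\mathbb HP^2\times\mathbb R^{n-8}$. This settles $M=S^3$.

Hoelzel's theorem [Ho, Theorem A] states that an open convex $O(n)$-invariant cone containing the curvature tensor of $S^3\times\mathbb R^{n-3}$ is stable under surgeries of codimension at least 4. The remaining case now follows from Stolz's theorem, shrinking fibres, and Lemma 5.1 with $k=3$. ∎

**Proof of (a).** Take a metric $g$ on $M$ as in Lemma 6.1. Condition (8) is open, and it is convex in $S$. So a partition of unity gives a smooth positive definite tensor $S$ on $M$ satisfying (8) at every point. By compactness, $F_{R_g,S}$ has a positive lower bound. By Nash's embedding theorem [Na],
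$$S=du_1^2+\dots+du_d^2$$
for smooth functions $u_i$ on $M$.

Let $J\ge1$ and $k\ge2dJ$. Fix metrics on $Y$ and $Z$. For each $i$ and each sign, multiply the metrics of $J$ of the factors of $Y^k$ by
$$\exp\big(\pm2u_i/\sqrt{2J\dim Y}\big),$$
using each factor at most once. Leave the other factors and $Z$ unwarped.

By Lemma 2.2, it suffices to prove $s_p>0$ for the frozen metric $g+h$ on $M\times\mathbb R^m$, where $m=\dim(Y^k\times Z)$. Here $h$ is diagonal and $\det h=1$. Moreover $\operatorname{tr}(P_XP_{X'})=S(X,X')$, so the notation agrees with Section 2.

For unit vectors $X,X'$, the operator norms of $P_X$ and $h^{-1}\nabla^2_{X,X'}h$ are $O(J^{-1/2})$. Here and below, the constants are independent of $J$, $k$ and $Z$. By (2), the value of $R$ on unit vectors, at least one of which lies in $\mathbb R^m$, is $O(J^{-1/2})$. By (3) and (4),
$$\operatorname{scal}=\operatorname{scal}_g-\operatorname{tr}S,\qquad\operatorname{Ric}|_{TM}=\operatorname{Ric}_g-S,\qquad\operatorname{Ric}(X,\xi)=0,$$
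and $\operatorname{Ric}(\xi,\xi)=O(J^{-1/2})$ for unit $\xi\in\mathbb R^m$.

Let $v_1,\dots,v_p$ be an orthonormal basis of a $p$-plane $V$. Let $\Lambda$ be the compression of $\Pi_V$ to $TM$, so that $0\le\Lambda\le1$. Then
$$
\begin{aligned}
s_p(V)&=\operatorname{scal}-2\sum_i\operatorname{Ric}(v_i,v_i)+\sum_{i,j}R(v_i,v_j,v_i,v_j)\\
&=\operatorname{scal}_g-\operatorname{tr}S-2\operatorname{tr}\big((\operatorname{Ric}_g-S)\Lambda\big)+R_g[\Lambda]+O(J^{-1/2})\\
&=F_{R_g,S}(1-\Lambda)+O(J^{-1/2}).
\end{aligned}
$$
This is positive for large $J$. Take $k_0=2dJ$. ∎

Multiplication by $\alpha(Y_8)$ is the Bott isomorphism. So (a) shows, for every $p$, that a 2-connected $M$ of dimension at least 7 has $\alpha(M)=0$ if and only if $M\times Y_8^k$ admits $s_p>0$ for large $k$. Taking $M=Q$, we see that for no $p$ does $s_p>0$ force the coefficient of $q$ in the Witten genus to vanish.

**Proof of (b).** If some connected sum of copies of $M$ admits $s_p>0$, then $\hat A(M)=0$ by Lichnerowicz's theorem and the additivity of $\hat A$.

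Conversely, let $\hat A(M)=0$ and $n=\dim M$. Then $\phi_W(M)$ is an integral cusp form, so it lies in $\Delta\cdot\mathbb Z[\frac16][E_4,E_6]$.

McTague's theorem [Mc, Theorem 1] states that, after inverting 6, the kernel of $\phi_W$ on $\Omega^{\rm string}_*$ is the ideal of $\mathbb OP^2$-bundles. These bundles have structure group $F_4$, acting by isometries. Together with (7), this gives a relation
$$6^j[M]=[E]+\sum_{8u+12v=n-24}c_{uv}\,[Q\times Y_8^u\times Y_{12}^v],\qquad c_{uv}\in\mathbb Z,$$
where $E$ is such a bundle.

Apply (a) to $Q$ with $p=6$, once with $Y=Y_8$ and once with $Y=Y_{12}$. For $n$ at least some fixed $n_0$, every term of the sum has $u$ or $v$ above the corresponding $k_0$. So every manifold on the right admits $s_6>0$.

The connected sum of $6^j$ copies of $M$ is $p$-connected and represents $6^j[M]$. Since $p+2\le8$, Theorem 4 with $\ell=8$ gives it a metric with $s_p>0$. ∎
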